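\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Ex}{\operatorname{Ex}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Ot}{\tilde O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}

\title{Dynamic Maintenance of the Spectral Gap in Subpolynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a fully dynamic algorithm for the spectral gap of a weighted, undirected graph with $n$ nodes. The goal is to maintain the second smallest eigenvalue of the Laplacian, or of the normalized Laplacian, while edges are inserted and deleted. For every constant $\epsilon>0$ and polynomially bounded weights, we maintain a $(1\pm\epsilon)$-approximation in amortized time $n^{o(1)}$ against an oblivious adversary. To our knowledge, the fastest earlier method with even a constant approximation ratio recomputes the eigenvalue on a dynamic sparsifier, in time $\Ot(n)$ per query.

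As consequences, we can certify constant expansion and approximate the mixing time of a dynamic graph in the same time.

Our starting point is the approach of Forster, Goranci, and Henzinger [SODA '21] to dynamic tree embeddings, in which a decremental structure that changes rarely is bootstrapped into a fully dynamic one. We use their decremental low-diameter decomposition to build a vertex sparsifier with few changes for a class of indefinite quadratic forms. A pruning step then shows that either this sparsifier preserves the answer or the gap stays small for many updates.
\end{abstract}

\section{Introduction}

The spectral gap is the standard efficiently computable measure of how well a graph is connected. It certifies that a graph is an expander, governs the convergence of random walks, and bounds the conductance from both sides. Given edge weights $w$ and node masses $M$, it is
\[
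\lambda_2=\min_{f\text{ non-constant}}\frac{\sum_{(x,y)\in E}w(x,y)(f(x)-f(y))^2}{\min_c\sum_{x}M(x)(f(x)-c)^2}.
\]
Unit masses give the algebraic connectivity, and weighted degrees give the gap of the normalized Laplacian. A $(1\pm\epsilon)$-approximation can be computed in nearly linear time~\cite{ST14}.

Much less is known when the graph changes. One can maintain a spectral sparsifier~\cite{ADK16} and run the static algorithm on it, which takes time $\Ot(n)$ per query. We know of no algorithm that beats this linear bound for both updates and queries, even with a constant approximation ratio. The eigenvector may be spread over the whole graph, and a single update may replace it by an unrelated one.

We show that subpolynomial time suffices. Our main result (Theorem~\ref{thm:main}) is an algorithm that explicitly maintains a $(1\pm\epsilon)$-approximation of $\lambda_2$ under edge insertions, edge deletions, and mass changes in amortized time $n^{o(1)}$. It works for all graphs with polynomially bounded weights and masses, whatever the value of the gap, and for every $\epsilon$ with $1/\epsilon=(\log n)^{o(1)}$. It is randomized, assumes an oblivious adversary, and does not maintain an eigenvector. The $o(1)$ in the exponent decays slowly: our recursion contributes $O(\log\log\log n/\log\log n)$ for constant $\epsilon$.

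We give two applications in the same update time. (1) We maintain an $O(\phi^{-1/2})$-approximation of the conductance $\phi$, which is a constant approximation on expanders. (2) We maintain the absolute spectral gap up to $1\pm\epsilon$ and the mixing time up to $O(\log n)$.

\paragraph{Technical contribution.}
Forster, Goranci, and Henzinger~\cite{FGH21} maintain probabilistic tree embeddings by combining two ideas. They maintain low-diameter decompositions (LDDs) under deletions so that each node changes its cluster only $O(\log n)$ times. This gives a small auxiliary graph that changes rarely, so they can run a fully dynamic algorithm on it recursively. We use both ideas. We need three further steps.

(1) Comparing $\lambda_2$ with a threshold amounts to testing whether a Laplacian minus a sparse signed matrix is positive semidefinite. We describe such forms by \emph{gain graphs}, in which some edges multiply the value of a random walk by a real number. Eliminating nodes from a gain graph yields a power series over walks. Its truncation is again a gain graph, and the margin of the test is almost unchanged.

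(2) The series converges only if the form is safely positive on the eliminated nodes. We therefore first \emph{prune} a small set of nodes, which are kept as terminals. If a small set with this effect exists, then we find a slightly larger one by hitting random walks started from the offending eigenvectors. Otherwise no short sequence of updates can make the test succeed, and there is nothing to maintain.

(3) To recurse, we must shrink the graph by a factor $k$ while making far fewer than $k$ changes per update. We sample walks according to effective resistance, which raises two problems. First, deletions increase resistances, and we must find the affected walks. We build a decremental graph whose \emph{distances} dominate the resistances and are small on average for every terminal set. The LDDs of~\cite{FGH21} then report which estimates change. Second, a new terminal may cut many sampled walks. We prevent this with additional terminals, chosen using an independent sample.

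\subsection*{Related Work}

The characteristic polynomial can be maintained under rank-one updates in roughly quadratic time~\cite{FS11}. Adil and Saranurak~\cite{AS25} approximate the largest eigenvalue of an explicit positive semidefinite matrix under decreasing updates. The gap instead corresponds to the largest eigenvalue of a dense inverse, and we allow updates in both directions. Conductance has an $n^{o(1)}$-approximation in time $n^{o(1)}$~\cite{GRST21}, and cut problems have polylogarithmic approximations in small polynomial time~\cite{GHK26}. These results determine $\lambda_2$ only up to the quadratic loss in Cheeger's inequality.

The closest work technically is the dynamic Schur complement of Durfee, Gao, Goranci, and Peng~\cite{DGGP19}. From it we take the sampling of walks from both ends of an edge, the random terminals, and the fast simulation of weighted walks. Chen et al.~\cite{CGH20} apply it recursively, with $\poly(k)$ changes per update on each level, to maintain effective resistances in time $n^{2/3+o(1)}$. Recent work maintains resistances in the partially dynamic setting~\cite{GKP26} and in graphs that are promised to be expanders~\cite{PSYZ26}. Our algorithm can monitor such a promise.

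Bounding resistances by distances in random graphs goes back to~\cite{LPP99,KP12}, and our girth argument follows Kapralov and Panigrahy~\cite{KP12}. The trace potential in our pruning step is in the spirit of matrix multiplicative weights~\cite{AK07}. We merge groups of walks by the logarithmic method~\cite{BS80}.

\section{Preliminaries}

\paragraph{Basic Terminology.}
All graphs have at most $n$ nodes and $n^{O(1)}$ edges, and isolated nodes are not stored. Parallel edges are allowed. An edge has conductance $w(e)\in[1/W,W]$ and resistance $r(e)=1/w(e)$, where $\log W=O(\log^2n)$. Each edge, including a loop, gives two \emph{arcs}, and $\deg(v)$ is the total conductance of the arcs leaving $v$. A random walk chooses arcs proportionally to conductance. We identify quadratic forms with symmetric matrices. Operations on real numbers have unit cost.

The adversary is \emph{oblivious}: it fixes a sequence of $n^{O(1)}$ updates in advance. With high probability (whp) means with probability $1-n^{-c}$ for any desired constant $c$.

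We use parameters $\gamma\ge2$, $\eta\le1/100$, $k\ge\log n$, and an odd $t\ge3$, with $\gamma^t,1/\eta,k\le n$. From here through Lemma~\ref{lem:phase}, $\Ot(\cdot)$ hides factors polynomial in $\log n$, $\gamma^t$, and $1/\eta$, but not in $k$.

\paragraph{Gain Graphs.}
In a \emph{gain graph} $G$, every edge is \emph{ordinary} or \emph{special}. A special edge may be a loop and has a \emph{gain} $a(e)\in[-\gamma,\gamma]$. With $x,y$ denoting the endpoints of $e$, define
\begin{align*}
N_G(f)&=\sum_{e\text{ ordinary}}w(e)(f(x)-f(y))^2+\sum_{e\text{ special}}w(e)(f(x)^2+f(y)^2),\\
A_G(f)&=\sum_{e\text{ special}}2a(e)w(e)f(x)f(y).
\end{align*}
Thus $|A(f)|\le\gamma N(f)$. For $0<\theta\le1/4$, suppose that $A\succeq-(\frac12-\theta)N$. We then call $G$ \emph{$\theta$-small} if $A\preceq(1-\theta)N$, and \emph{$\theta$-large} if $A(f)>(1+\theta)N(f)$ for some $f$. A \emph{$\theta$-tester} is a fully dynamic algorithm that accepts whenever the current gain graph is $\theta$-small and rejects whenever it is $\theta$-large. At other times it may answer arbitrarily.

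The \emph{grounded graph} $G^\circ$ has a new node $o$, and each special edge $(x,y)$ is replaced by edges $(x,o)$ and $(y,o)$ of the same conductance. Then $N_G$ is the energy in $G^\circ$ with $f(o)=0$. Let $g(x)$ be the total conductance between $x$ and $o$, and let $R$ denote effective resistance in $G^\circ$. When working in $G^\circ$, we regard $o$ as a member of every terminal set.

\paragraph{Excursions.}
For a walk $\omega=(v_0,e_1,\dots,e_j,v_j)$ with $j\ge1$, let
\[
\mu(\omega)=\frac{\prod_{i=1}^jw(e_i)}{\prod_{i=1}^{j-1}\deg(v_i)},\qquad r(\omega)=\sum_{i=1}^jr(e_i).
\]
It is a \emph{$C$-excursion} if its ends are in $C$ and its inner nodes are not. The gain graph $G/C$ has an edge of conductance $\mu(\omega)/2$ between the ends of each $C$-excursion $\omega$. This edge is ordinary if $\omega$ has no special edge. Otherwise it is special. Its gain is the product of the gains on $\omega$ if $\omega$ crosses special edges at most $t$ times, and $0$ if it crosses them more often. So the gains of $G/C$ are bounded by $\gamma^t$. Ordinary loops are ignored.

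The random-walk formula for Schur complements (see~\cite{DGGP19}), applied to $G^\circ$, gives
\begin{equation}\label{eq:sc}
N_{G/C}(f)=\min\{N_G(h): h|_C=f\}.
\end{equation}
Indeed, the total measure of the special excursions from $x$ equals that of the excursions from $x$ to $o$ in $G^\circ$. In particular, $(f(x)-f(y))^2\le R(x,y)N_{G/C}(f)$ for connected $x,y\in C\cup\{o\}$.

\paragraph{Dense Sets.}
Fix $K=\Theta(k\log n)$. A set $T$ is \emph{dense} if every node outside $T$ has at most $k$ incident edges and, whp, a random walk from any given node visits at most $K$ distinct nodes before reaching $T$. Supersets of dense sets are dense. In a graph with $m$ edges, take the nodes with more than $k$ edges and every other non-isolated node with probability $1/k$. A fixed list of $K$ nodes is missed with probability at most $e^{-K/k}$. By Markov's inequality and a union bound, whp this set is dense, and its size is $O(m/k+\log n)$.

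\paragraph{Tools.}
We use the following result, which is Corollary~3.8 of~\cite{FGH21}.

\begin{theorem}[\cite{FGH21}]\label{thm:ldd}
Let $Q$ be a graph with $n'$ nodes, $m'$ edges, and lengths in $[1,W']$, undergoing oblivious deletions, and let $\beta\in(0,1)$. One can maintain a partition into clusters of weak diameter $O(\beta^{-1}\log^2n')$ such that, at any time, an edge of length $\ell$ joins different clusters with probability at most $\beta\ell$. Each node changes its cluster $O(\log n')$ times, and all changes are reported. With probability $1-1/\poly(n')$, the total time is $m'^{1+o(1)}\log W'$.
\end{theorem}

We also use nearly linear time solvers for grounded Laplacians~\cite{ST14}, and the following consequence of the matrix Bernstein inequality~\cite{Tro12}. Suppose that independent random forms satisfy $0\preceq Y_i\preceq(2/\sigma)N$ and $\sum_i\Ex Y_i\preceq4N$, where $\sigma=\Theta(\xi^{-2}\log n)$. Then whp $-\xi N\preceq\sum_i(Y_i-\Ex Y_i)\preceq\xi N$.

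\section{Decremental Vertex Sparsifier}

In this section we are given a gain graph $G$ with at most $m$ edges, an integer $J\ge\max(m/k,k)$, and a dense set $T_0$ of size at most $J$. Each of $J$ oblivious operations \emph{marks} at most two nodes and may delete an edge between them. After $\tau$ operations, $G_\tau$ is the graph and $T_\tau$ consists of $T_0$ and the marked nodes. We write $R_\tau$ for resistance in $G^\circ_\tau$. Nodes outside $T_\tau$ have the same edges in $G$ and $G_\tau$.

Our goal is to maintain a set $C_\tau\supseteq T_\tau$ and an approximation of $G_\tau/C_\tau$ that changes only $\Ot(J)$ times. We first analyze a random-walk process, then use it to estimate resistances, and finally construct the sparsifier.

\subsection{Analysis of a Random-Walk Process}

The following process runs in $G$ or in $G^\circ$. A \emph{probe} of rate $\kappa$ starts at an arc $e$, its \emph{anchor}. With probability $1-e^{-\kappa r(e)}$ it is void. Otherwise two independent random walks, its \emph{arms}, start at the two ends of $e$. An arm stops when it is in $T_0$. Whenever it chooses an arc $e'$, it dies with probability $1-e^{-\kappa r(e')}$ instead of crossing it.

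The \emph{trace} of the probe is the reversed first arm, followed by the anchor and the second arm. If both arms visit $C\supseteq T_0$, then the part of the trace between their first visits is \emph{the $C$-excursion of the probe}.

For each arm we store the distinct nodes in order of first visit. With each of them we store the number of special edges crossed so far, capped at $t+1$, and the product of their gains if the cap is not reached. Whp the list has at most $K$ nodes outside $T_0$. To generate it, we repeatedly sample the next event: a new node, one of the first $t+1$ special crossings, or death. This is the exit distribution of an absorbing chain on the visited nodes, so a probe takes time $\Ot(\poly(k))$.

\begin{lemma}\label{lem:probe}
Start one probe of rate $\kappa$ at every arc.
\begin{enumerate}
\item[(a)] The expected number of probes with $C$-excursion $\omega$ is $\mu(\omega)r(\omega)e^{-\kappa r(\omega)}$. In particular, the sum of $\mu(\omega)r(\omega)$ over all $C$-excursions is at most the number of arcs.
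\item[(b)] The expected number of occurrences of a walk $\omega$ in the traces is at most $3\mu(\omega)/\kappa$. The expected number of times that arms choose an arc $e$ is at most $2w(e)/\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\omega$ has no inner node in $T_0$, the probe anchored at its $i$-th arc follows $\omega$ in both directions with probability $r(e_i)\mu(\omega)e^{-\kappa r(\omega)}$. Summing over $i$ gives (a), and $\kappa=0$ gives its second statement. The same sum bounds the occurrences that contain the anchor by $\mu(\omega)/\kappa$.

Next consider a second arm that chooses the arcs of $\omega$ consecutively, where it may die on the last one. Let $\omega'$ be the part of the trace from the anchor $e'$ to the start of $\omega$. This event has probability at most $r(e')e^{-\kappa r(\omega')}\mu(\omega'\omega)$. Moreover, $\mu(\omega'\omega)/\mu(\omega)$ is the probability that a random walk from the start of $\omega$ follows $\omega'$ backwards. Let $r_1,r_2,\dots$ be the resistances along this random walk. The sum over $\omega'$ is at most
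\[
\mu(\omega)\,\Ex\sum_{j\ge1}r_je^{-\kappa(r_1+\dots+r_j)}\le\mu(\omega)\int_0^\infty e^{-\kappa s}\,ds=\mu(\omega)/\kappa .
\]
First arms are symmetric. This proves both statements in (b).
\end{proof}

Let $\xi=\eta/(c_0\gamma^t)$ for a large constant $c_0$, let $\Lambda=\Theta(\log n)$ be large enough, and let $\kappa_0=\xi/(mnW)$. We use the set $\cK$ of the $\Ot(1)$ rates $\kappa_0(1+\xi)^i\le2\Lambda W$, $i\ge0$. Comparison with $\int e^{-\kappa r}d\kappa$ shows, for all $r\ge1/W$,
\begin{equation}\label{eq:quad}
1-\kappa_0r-\xi\;\le\;r\sum_{\kappa\in\cK,\ \kappa r\le\Lambda}\xi\kappa e^{-\kappa r}\;\le\;1+\xi .
\end{equation}

\subsection{Decremental Resistance Estimates}

Let $\bar m\le4m$ be the number of arcs of $G^\circ$. For every $\kappa\in\cK$ and every $\ell=2^{-i}/\kappa$ with $0\le i\le\log_2\bar m$, start $\lfloor\bar m\kappa\ell\rfloor$ probes of rate $\kappa$ in $G^\circ$ at independent uniformly random arcs.

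The \emph{guide graph} $Q_\tau$ contains the edges of $G_\tau^\circ$, with lengths $r(e)$. It also has a node $z$ for each non-void probe whose anchor has not been deleted. We join $z$, by edges of length $\ell_z=\ell$, to all nodes that either arm visits up to and including its first visit to $T_\tau$. The guide graph only loses edges, so its distance $d_\tau$ is non-decreasing in $\tau$.

\begin{lemma}\label{lem:dominate}
There is $\alpha=\Ot(1)$ such that, for fixed $\tau,x,y$, we have $R_\tau(x,y)\le\alpha d_\tau(x,y)$ with probability at least $1/2$.
\end{lemma}

\begin{proof}
If $x$ and $y$ are disconnected in $G^\circ_\tau$, both sides are infinite. Otherwise let $R=R_\tau(x,y)$, and let $f$ be the potential of the unit current from $x$ to $y$. It has energy $R$, it is harmonic except at $x$ and $y$, and it changes by at most $r(e)$ along each edge $e$. Let $\osc(z)$ be the difference between the largest and smallest value of $f$ on the neighbors of $z$.

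Consider an arm $X_0,X_1,\dots$, stopped at $T_\tau$. If it dies, include the fatal step. Let $V$ be the sum of the squared increments of $f$ along it. The increments of the steps that start outside $\{x,y\}$ form a martingale $Z_j$. By Doob's inequality, $U=2\sup_j|Z_j|+\sqrt V$ satisfies $\Ex U^2=O(\Ex V)$. Between two times with no visit to $\{x,y\}$ strictly in between, $f$ changes by at most $U$. In particular, $R\le U$ if both $x$ and $y$ are visited. Splitting the arm at its first visit to $\{x,y\}$ and at its last visit up to time $j$, we get $|f(X_j)-f(X_0)|\le3U$.

Now start one probe at every arc of $G_\tau^\circ$. By Lemma~\ref{lem:probe}(b), the expected sum of the values $V$ is $O(R/\kappa)$. The squared increments on the anchors also sum to $O(R/\kappa)$ in expectation, because $e^{-\kappa r(e)}\le w(e)/\kappa$. Hence a probe at a random arc has $\Ex\osc(z)^2=O(R/(\bar m\kappa))$. Each of the $\Ot(1)$ pairs $(\kappa,\ell)$ therefore contributes $O(R)$ to $\Ex\sum_z\osc(z)^2/\ell_z$. For a suitable $2\le\alpha=\Ot(1)$, this sum is at most $2\alpha R$ with probability at least $1/2$.

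In that case, follow a shortest path from $x$ to $y$ in $Q_\tau$. Passing through $z$ has length $2\ell_z$ and changes $f$ by at most $\osc(z)\le\alpha\ell_z+\osc(z)^2/(4\alpha\ell_z)$. Thus $R\le\frac\alpha2d_\tau(x,y)+R/2$.
\end{proof}

For $C\supseteq T_J$, a $C$-excursion $\omega$ of $G^\circ$ either survives in $G^\circ_J$ or is a single deleted edge. Let $\varphi(\omega)$ be the distance $d_J$ between its ends in the first case, and $r(\omega)$ in the second. At every time $\tau$ at which $\omega$ exists, its ends are within distance $\varphi(\omega)$ in $Q_\tau$.

\begin{lemma}\label{lem:sum}
Whp, every $C\supseteq T_J$ with at most $4J$ nodes of $G$ satisfies $\sum_\omega\mu(\omega)\varphi(\omega)=\Ot(J)$, where the sum is over the $C$-excursions of $G^\circ$.
\end{lemma}

\begin{proof}
Deleted edges contribute $O(J)$. The surviving excursions with $r(\omega)>1/\kappa_0$ have total measure at most $\kappa_0\bar m$ and $\varphi(\omega)\le nW$, so they contribute $O(1)$. Every other excursion lies, for some $\kappa\in\cK$, in the set $\Omega_\kappa$ of surviving excursions with $\kappa r(\omega)\in[\frac12,1]$. On this set $\varphi(\omega)\le1/\kappa$, and $\mu(\Omega_\kappa)\le2\kappa\bar m$.

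Fix $C,\kappa,\ell$, and let $h=2\lceil\log_2(n+1)\rceil$. Reveal the probes for $(\kappa,\ell)$ one by one and build a graph $F$ on $C$. Call $\omega\in\Omega_\kappa$ \emph{open} if its ends are more than $h$ hops apart in $F$. If the $C$-excursion of the next probe is open, add an edge between its ends. Then $F$ has girth more than $h$ and thus at most $3|C|$ edges. Each of its edges corresponds to a path of length $2\ell$ in $Q_J$.

Suppose that the open excursions have measure at least $y/\ell$ at the end, and hence throughout. By Lemma~\ref{lem:probe}(a), each of the at least $\bar m\kappa\ell/2$ probes then added an edge with conditional probability at least $y/(6\bar m\kappa\ell)$. For a large enough $y=\Theta(J\log n)$, the probability that this happens with only $3|C|$ additions is $e^{-\Omega(y)}$. This allows a union bound over the $n^{O(J)}$ choices of $C,\kappa,\ell$. Hence whp
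\[
\mu\{\omega\in\Omega_\kappa:\varphi(\omega)>2h\ell\}\le y/\ell\qquad\text{for all }C,\kappa,\ell .
\]
The values $\ell$ double from less than $2/(\kappa\bar m)$ up to $1/\kappa$. The excursions with $\varphi(\omega)\le2h\ell$ for the smallest $\ell$ contribute at most $8h$, and each further $\ell$ contributes $O(hy)$.
\end{proof}

\begin{lemma}\label{lem:estimates}
In total time $\Ot(J\poly(k)n^{o(1)})$ we can maintain a label for each node such that each label changes $\Ot(1)$ times. From the labels of $x$ and $y$ we can compute a value $D_\tau(x,y)$ in time $\Ot(1)$. There are $O(\log n)$ guide graphs with distances $d^{(i)}_\tau$ such that whp, for all $\tau,x,y$,
\[
R_\tau(x,y)\le D_\tau(x,y)\le\Ot(1)\sum_id_\tau^{(i)}(x,y).
\]
\end{lemma}

\begin{proof}
Take $\Theta(\log n)$ independent guide graphs. Each has $\Ot(mK)$ edges. Scale the lengths to be at least $1$ and round them up to integers. On each guide graph, run $\Theta(\log n)$ copies of Theorem~\ref{thm:ldd} for each of the $\Ot(1)$ relevant powers of two $\beta$. Their deletions depend only on the operations and the probes, so they are oblivious. If a copy exceeds its time bound, replace its clusters by singletons. The label of a node lists its clusters.

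In one guide graph, estimate $d_\tau(x,y)$ by the smallest diameter bound of a cluster containing both nodes, or by $0$ if $x=y$. This never underestimates. If $\beta d_\tau(x,y)\le1/4$, a union bound along a shortest path shows that each copy keeps $x$ and $y$ together with constant probability. So whp the estimate is $O(\log^2n)d_\tau(x,y)$. Let $D_\tau$ be $\alpha$ times the maximum estimate over all guide graphs, and apply Lemma~\ref{lem:dominate}.
\end{proof}

We now fix all random choices of this subsection and assume that Lemmas~\ref{lem:sum} and~\ref{lem:estimates} hold. For an excursion $\omega$ of $G_\tau$ with ends $x,y$, put $D_\tau(\omega)=D_\tau(x,y)$ if it is ordinary and $D_\tau(\omega)=D_\tau(x,o)+D_\tau(y,o)$ if it is special. Define $R_\tau(\omega)$ in the same way, and note that $R_\tau(\omega)\le2r(\omega)$.

\subsection{Decremental Sparsifier with Few Changes}

A \emph{schedule} is a sequence $C_0\subseteq\dots\subseteq C_J$ with $T_\tau\subseteq C_\tau$ and $|C_J|\le4J$. There are $n^{O(J)}$ schedules. We first analyze a fixed schedule and then show how to choose one.

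Let $\sigma=\Theta(\xi^{-2}\log n)$ and $\rho=\lceil\sigma\Lambda\rceil$. A \emph{family} consists of $\rho$ independent probes in $G$ for every arc and every $\kappa\in\cK$. Each probe has a base conductance $c=\xi\kappa/(2\rho)$ and an independent uniform priority in $[0,1]$. Let $\omega_\tau$ be its $C_\tau$-excursion, provided that this exists and the anchor has not been deleted.

Let $p_\tau\le1$ be the smallest power of two that is at least the reciprocal of the family size and at least $\min(1,\sigma cD_{\tau'}(\omega_{\tau'}))$ for all $\tau'\le\tau$ at which $\omega_{\tau'}$ exists. The probe is \emph{active} if its priority is at most $p_\tau$. Active probes stay active. For each active probe with an excursion, the graph $H_\tau$ has an edge of conductance $c/p_\tau$ with the ends, type, and gain of $\omega_\tau$.

\begin{lemma}\label{lem:sample}
Fix a schedule independently of the family. The expected number of probes that become active is $\Ot(J)$. Whp, for every $\tau$ and $f$, with $G'=G_\tau/C_\tau$,
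\begin{equation}\label{eq:approx}
|N_{H_\tau}(f)-N_{G'}(f)|\le\eta N_{G'}(f),\qquad|A_{H_\tau}(f)-A_{G'}(f)|\le\eta N_{G'}(f).
\end{equation}
\end{lemma}

\begin{proof}
Map each trace to $G^\circ$ by routing its special edges through $o$. Then every $\omega_\tau$ splits into $C_J$-excursions of $G^\circ$ that exist at time $\tau$. By the triangle inequality, $\max_\tau D_\tau(\omega_\tau)$ is at most $\Ot(1)$ times the sum of $\varphi$ over all $C_J$-excursions in the mapped trace and over all guide graphs.

Each such excursion of $G^\circ$ corresponds to a walk of $G$ with the same measure $\mu$, obtained by replacing its edges at $o$ by the special edges they came from. By Lemmas~\ref{lem:probe}(b) and~\ref{lem:sum},
\[
\Ex\sum_{\text{probes}}p_J\le2+\Ot(1)\sum_{\kappa\in\cK}\rho\cdot\frac{\xi\kappa}{2\rho}\cdot\frac3\kappa\cdot\Ot(J)=\Ot(J).
\]

For \eqref{eq:approx}, omit the edges with $\kappa r(\omega_\tau)>\Lambda$. Whp there are none, since such an edge requires the anchor or one arm to survive resistance $\Lambda/(3\kappa)$. Let $Y$ and $X$ be the contributions of one probe to $N_{H_\tau}$ and $A_{H_\tau}$. We have $Y\preceq(c/p_\tau)R_\tau(\omega_\tau)N_{G'}\preceq N_{G'}/\sigma$. For $p_\tau<1$ this follows from $R_\tau\le D_\tau$, and for $p_\tau=1$ from $2cr(\omega_\tau)\le\Lambda/\rho$. Also $0\preceq Y+\gamma^{-t}X\preceq2Y$.

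The value $p_\tau$ does not depend on the priority. So by Lemma~\ref{lem:probe}(a), each excursion $\omega$ appears with expected conductance $\mu(\omega)/2$ times the middle term of \eqref{eq:quad} for $r=r(\omega)$. Since $R_\tau(\omega)\le2nW$, the bias in $N$ is at most
\[
\Big(\xi+\kappa_0nW\sum_\omega\mu(\omega)r(\omega)\Big)N_{G'}\preceq3\xi N_{G'}.
\]
The bias in $A$ is at most $\gamma^t$ times this bound. Matrix concentration for the sums of $Y$ and of $Y+\gamma^{-t}X$ now bounds both errors by $O(\xi\gamma^t)N_{G'}\preceq\eta N_{G'}$.
\end{proof}

The \emph{live list} of an arm at time $\tau$ consists of the distinct nodes it visits before reaching $C_\tau$. A probe is \emph{cut} in step $\tau$ if it is active at time $\tau-1$ and one of its live lists at that time meets $C_\tau$. Apart from cuts, the edge of an active probe changes only when its anchor is deleted or $p_\tau$ grows, which happens $O(\log n)$ times. It remains to choose a schedule with few cuts.

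\begin{lemma}\label{lem:lists}
Given $s$ lists of at most $K$ distinct nodes each and $\Gamma\ge1$, we can find a set $S$ of $O(s\log(sK)/\Gamma)$ nodes in time $\Ot(sK^2)$ with the following property. If each list is truncated before its first node in $S$, then every node lies in at most $\Gamma$ lists.
\end{lemma}

\begin{proof}
If $s\le\Gamma$, take $S=\emptyset$. Otherwise call a node \emph{heavy} if it lies in more than $\Gamma$ current lists. Let $b_i$ be the number of heavy nodes in list $i$, and let $b=\sum_ib_i\le sK$. The \emph{score} of a heavy node is the number of occurrences of heavy nodes that truncating at it would remove. The scores sum to $\sum_ib_i(b_i+1)/2\ge b^2/(2s)$, and there are at most $b/\Gamma$ heavy nodes. Adding a node of maximum score to $S$ therefore multiplies $b$ by at most $1-\Gamma/(2s)$. Repeat until $b=0$. Each list is truncated or loses a heavy node $O(K)$ times, and each time its scores are updated in time $\Ot(K)$.
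\end{proof}

To choose the schedule, we generate $K$ independent \emph{training families}, which are never used for the output. We partition the arms of their active probes into groups. Let $C_0=T_0$. Step $\tau$ works as follows.
\begin{enumerate}
\item The arms that became active at time $\tau-1$, if any, form a new group. While another group has the same value of $\lfloor\log_2(\text{size})\rfloor$, merge it into the new group.
\item Apply Lemma~\ref{lem:lists} to the live lists of the new group to get a set $S_\tau$.
\item Set $C_\tau=C_{\tau-1}\cup T_\tau\cup S_\tau$ and update all probes.
\end{enumerate}

\begin{lemma}\label{lem:schedule}
For a suitable $\Gamma=\Ot(K)$, whp these sets form a schedule under which the probes of an independent family are cut $\Ot(J)$ times in total.
\end{lemma}

\begin{proof}
For a fixed schedule, the number of training probes that become active is a sum of independent indicators with mean $\Ot(KJ)$. By a Chernoff bound and a union bound, whp at most $s^*=\Ot(KJ)$ arms become active under \emph{every} schedule.

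Each arm belongs to a new group $O(\log n)$ times. As long as at most $s^*$ arms are active, the sets $S_\tau$ therefore have total size $O(s^*\log^2n/\Gamma)$. This is at most $J$ for a suitable $\Gamma=\Theta(s^*\log^2n/J)$. If this size bound holds up to step $\tau-1$, then $C_0,\dots,C_{\tau-1}$ extend to a schedule by adding only marked nodes. So at most $s^*$ arms are active at time $\tau-1$, and the bound holds up to step $\tau$. By induction we obtain a schedule.

In step $\tau$, every group except the new one has at most $\Gamma$ live lists through each node. The number of cuts of training probes is thus at most the size of the new group plus $O(\Gamma\log n)|C_\tau\setminus C_{\tau-1}|$. Over all steps this is $\Ot(KJ)$.

To transfer this bound to a fresh family, count at most $2K$ cuts per probe, which whp omits none. For a fixed schedule, let $y$ be the expected count for one family. The count for the training families is a sum of independent variables in $[0,2K]$ with mean $Ky$. It is below $Ky/2$ with probability at most $e^{-y/16}$. By a union bound, whp every schedule has $y=O(J\log n)$ or a training count of at least $Ky/2$. Hence $y=\Ot(J)$ for the chosen schedule. By another Chernoff bound, an independent family is whp cut at most $2y+O(K\log n)=\Ot(J)$ times.
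\end{proof}

\begin{theorem}\label{thm:decremental}
There is a decremental algorithm that maintains a set $C_\tau\supseteq T_\tau$ and a gain graph $H_\tau$ on $C_\tau$, with gains bounded by $\gamma^t$ and conductances in $[1/W',W']$ for $W'=Wn^{O(1)}$. Whp, \eqref{eq:approx} holds at all times, there are $\Ot(J)$ edge insertions and deletions in $H_\tau$ including its initial edges, and the total time is $\Ot(J\poly(k)n^{o(1)})$.
\end{theorem}

\begin{proof}
Choose the schedule with the training families, and build $H_\tau$ from one further family. The approximation and the number of changes follow from Lemmas~\ref{lem:sample} and~\ref{lem:schedule} and a Chernoff bound on the number of active probes. The range of conductances follows from the ranges of $\kappa$ and $p_\tau$.

There are $\Ot(mK)$ probes. Register each probe at its $O(K)$ nodes and re-evaluate it whenever one of them is marked, enters $C_\tau$, or changes its label. Changes of the label of $o$ trigger a re-evaluation of all probes. By Lemma~\ref{lem:estimates}, there are $\Ot(K)$ re-evaluations per probe. Together with Lemma~\ref{lem:lists} and $m\le kJ$, this gives the time bound.
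\end{proof}

\section{Fully Dynamic Spectral Gap}

We now turn the decremental sparsifier into a fully dynamic tester, and then reduce the spectral gap to testing. For a set $C$, let $\nu(C)$ be the least $\nu$ such that $|A(f)|\le\nu N(f)$ for all $f$ that vanish on $C$. It does not increase when $C$ grows. Let $\cG_C$ be the inverse of the submatrix of $N$ outside $C$, padded with zeros. Components without a special edge or a node of $C$ play no role and are ignored, so this inverse exists.

\subsection{Pruning}

\begin{lemma}\label{lem:prune}
Let $G$ be a gain graph with at most $m$ edges, $J\ge\max(m/k,k)$, and $\eta\le\delta\le1/10$. There is an algorithm that runs in time $\Ot(J\poly(k))$ and either fails or returns a dense set $T_0$ with $|T_0|=\Ot(J)$ and $\nu(T_0)\le1-\delta/2$. If some set $T$ has $|T|\le2J$ and $\nu(T)\le1-3\delta$, then it does not fail. All guarantees hold whp.
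\end{lemma}

\begin{proof}
Start with a dense set $C$ of size $O(J)$, and from now on ignore the components without special edges. Let $U_C$ be the space of functions vanishing on $C$, with the inner product given by $N$. Let $\Pi_S$ be the orthogonal projection onto $U_S$. The operator $B=\cG_CA$ on $U_C$ is self-adjoint with norm $\nu(C)\le\gamma$. Put
\[
s=\lceil2\ln(2n)/\delta\rceil,\qquad\Phi(C)=\tr B^{2s},\qquad\zeta=\frac{\delta^2}{8\gamma^2},\qquad\pi=\frac{\zeta}{8\gamma^2}.
\]

\emph{One round.} Let $z$ be a standard Gaussian vector in $U_C$. Put $f'=B^{s-1}z$, let $b$ be the restriction of $Af'$ to the nodes outside $C$, and put $f=Bf'=\cG_Cb$. Then $\Phi(C)=\Ex\|f\|^2$. Define $q(x)=\Ex b(x)^2/g(x)$ for $g(x)>0$; elsewhere $b$ is zero.

With $O(\log n)$ samples we estimate $\Phi(C)$ and all $q(x)$ within a factor $2$. A sample takes $O(s)$ Laplacian solves; in particular, $z$ is obtained by applying $\cG_C$ to the net outflows of independent Gaussian edge flows of variance $w(e)$ in $G^\circ$. Solving to precision $(nW\gamma)^{-O(s)}$ costs a factor $\Ot(1)$ and makes the solver errors negligible.

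If the estimate of $\Phi(C)$ is at most $2(1-\delta)^{2s}$, return $C$. In this case $\nu(C)\le4^{1/(2s)}(1-\delta)\le1-\delta/2$.

Otherwise $\Phi(C)>(1-\delta)^{2s}$. Sample $y=\Theta(J\pi^{-2}\log n)$ nodes proportionally to the estimates of $q$. From each, run a random walk in $G^\circ$ until it reaches $o$ or a node of $G$ in $C$, and discard it in the latter case. As for probes, we generate only the list of distinct nodes. While some node of $G$ lies on more than $\pi y/(4J)$ remaining walks, add it to $C$ and discard these walks. Call the resulting set $C'$. It has at most $4J/\pi$ new nodes.

The algorithm fails if it has not returned after $2+\zeta^{-1}\ln(n\gamma^{2s}(1-\delta)^{-2s})=\Ot(1)$ rounds. Initially $\Phi\le n\gamma^{2s}$. It therefore suffices to show that $\Phi(C')\le(1-\zeta)\Phi(C)$ whenever $T$ exists. Write $\Phi=\Phi(C)$.

\emph{Adding $T$ would make progress.} Let $\psi$ be a unit eigenvector of $B$ whose eigenvalue has absolute value at least $1-2\delta$, and let $h=\Pi_{C\cup T}\psi$. Since $\langle\psi,h\rangle=\|h\|^2$,
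\[
(1-2\delta)\|h\|^2\le|\langle\psi,Bh\rangle|\le(1-3\delta)\|h\|^2+\gamma\|\psi-h\|\|h\|.
\]
As $\|h\|^2+\|\psi-h\|^2=1$, this gives $\|\psi-h\|^2\ge\delta^2/(2\gamma^2)$. The remaining eigenvalues contribute at most $n(1-2\delta)^{2s}\le\Phi/2$ to $\Phi$. Hence
\begin{equation}\label{eq:progress}
\Ex\|\Pi_{C\cup T}f\|^2\le(1-2\zeta)\Phi .
\end{equation}

\emph{The set $C'$ is almost as good.} For $S\supseteq C$ we have $\Pi_Sf=\cG_Sb$, and so $\|\Pi_Sf\|^2=b^\top\cG_Sb$. The entry $\cG_S(x,x')g(x')$ is the probability that a walk from $x$ enters $o$ from $x'$ without visiting $S$. Thus $\Delta=\cG_{C'}-\cG_{C'\cup T}$ is symmetric and entrywise non-negative. Moreover, $P(x)=\sum_{x'}\Delta(x,x')g(x')$ is the probability that the walk visits $T$ and avoids $C'$ before entering $o$. Using $2|b(x)b(x')|\le b(x)^2g(x')/g(x)+b(x')^2g(x)/g(x')$, we obtain
\begin{equation}\label{eq:cover}
\Ex\|\Pi_{C'}f\|^2-\Ex\|\Pi_{C'\cup T}f\|^2=\Ex\, b^\top\Delta b\le\sum_xq(x)P(x).
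\end{equation}

By Cauchy--Schwarz, $\sum_xb(x)^2/g(x)\le\gamma^2\sum_xg(x)f'(x)^2\le\gamma^2\|f'\|^2$. By H\"older's inequality,
\[
\sum_xq(x)\le\gamma^2\tr B^{2s-2}\le\gamma^2(n/\Phi)^{1/s}\Phi\le2\gamma^2\Phi .
\]
At most $\pi y/2$ of the sampled walks visit $T$ and avoid $C'$. A Chernoff bound and a union bound over the $n^{O(J/\pi)}$ candidates for $C'$ show that whp a fresh walk does so with probability at most $\pi$. Allowing for the errors in the estimates of $q$, the right side of \eqref{eq:cover} is at most $8\gamma^2\Phi\pi=\zeta\Phi$. With \eqref{eq:progress} this yields $\Ex\|\Pi_{C'}f\|^2\le(1-\zeta)\Phi$.

Finally, let $\psi_j$ be an orthonormal eigenbasis of the operator $\Pi_{C'}B$ on $U_{C'}$. By Jensen's inequality,
\[
\Phi(C')=\sum_j\langle\psi_j,B\psi_j\rangle^{2s}\le\sum_j\langle\psi_j,B^{2s}\psi_j\rangle=\Ex\|\Pi_{C'}f\|^2.\qedhere
\]
\end{proof}

\subsection{From Decremental to Fully Dynamic}

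\begin{lemma}\label{lem:eliminate}
Let $5\eta<\theta\le1/4$, and suppose that $\nu(C)<1$ and $\nu(C)^{t-1}\le\eta$. Let $H$ satisfy \eqref{eq:approx} with $G'=G/C$. If $G$ is $\theta$-small, then $H$ is $(\theta-5\eta)$-small. If $G$ is $\theta$-large, then $H$ is $(\theta-5\eta)$-large.
\end{lemma}

\begin{proof}
For $f$ on $C$, let $h$ be the minimizer in \eqref{eq:sc}. Its value $h(x)$ is the expected value of $f$ where a walk from $x$ first reaches $C$, counting $0$ if the walk crosses a special edge first. Put $B=\cG_C^{1/2}A\cG_C^{1/2}$ and $v=\cG_C^{1/2}Ah$, so $\|B\|=\nu(C)$. Splitting the excursions at their special edges gives
\[
A_{G'}(f)=\sum_{j=1}^th^\top A(\cG_CA)^{j-1}h=A(h)+v^\top(I-B^{t-1})(I-B)^{-1}v .
\]
Let $S=v^\top(I-B)^{-1}v\ge0$. Since $t-1$ is even,
\begin{equation}\label{eq:sandwich}
A(h)+(1-\eta)S\le A_{G'}(f)\le A(h)+S .
\end{equation}
In both cases of the lemma, it follows that $A_{G'}(f)\ge A(h)\ge-(\frac12-\theta)N_{G'}(f)$.

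Every extension of $f$ has the form $h+u$, where $u$ vanishes on $C$ and $N(h+u)=N(h)+N(u)$. Completing the square gives
\[
\min_u\,(N-A)(h+u)=N_{G'}(f)-A(h)-S .
\]
If $G$ is $\theta$-small, this minimum is at least $\theta N_{G'}(f)$. Hence $A_{G'}(f)\le(1-\theta)N_{G'}(f)$.

If $G$ is $\theta$-large, take a witness $\tilde f$ and let $f$ be its restriction to $C$. The minimum is less than $-\theta N(\tilde f)\le-\theta N_{G'}(f)$, so $A(h)+S>(1+\theta)N_{G'}(f)$. By \eqref{eq:sandwich},
\[
A_{G'}(f)\ge(1-\eta)(A(h)+S)+\eta A(h)>(1+\theta-2\eta)N_{G'}(f).
\]
Passing from $G'$ to $H$ by \eqref{eq:approx} changes each of these ratios by at most $3\eta$.
\end{proof}

\begin{lemma}\label{lem:phase}
Let $5\eta<\theta\le1/4$, $(1-\theta/6)^{t-1}\le\eta$, and $J\ge\max(m/k,k)$. Suppose we have a $(\theta-5\eta)$-tester $\mathcal B$ for gains bounded by $\gamma^t$. Then there is a $\theta$-tester for a gain graph with at most $m$ edges and a phase of $J$ updates. Whp it takes time $\Ot(J\poly(k)n^{o(1)})$, plus the time that $\mathcal B$ needs for $\Ot(J)$ oblivious updates starting from the empty graph.
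\end{lemma}

\begin{proof}
At the start of the phase, apply Lemma~\ref{lem:prune} with $\delta=\theta/3$. Let $T$ be the set of at most $2J$ endpoints of the edges updated in this phase. On functions that vanish on $T$, the forms $N$ and $A$ do not change during the phase. If the graph is $\theta$-small at some time in the phase, then $\nu(T)\le1-\theta$ already at its start. So if the pruning fails, we may reject throughout.

Otherwise, run Theorem~\ref{thm:decremental} with the set $T_0$ and with $\max(J,|T_0|)=\Ot(J)$ in place of $J$. For every update, mark the endpoints of the edge. Pass deletions of initial edges to the decremental algorithm. Keep the edges inserted during the phase, and not deleted since, in a set $I$. Run $\mathcal B$ on $H_\tau\cup I$ and copy its answer after each update has been processed. Its input does not depend on its own random choices.

The edges of $I$ have both ends in $C_\tau$, so $(G_\tau\cup I)/C_\tau$ has the same forms as $(G_\tau/C_\tau)\cup I$. Thus $H_\tau\cup I$ satisfies \eqref{eq:approx} for the current graph. The forms are unchanged on functions vanishing on $C_\tau\supseteq T_0$, so the current graph has $\nu(C_\tau)\le1-\theta/6$. Correctness follows from Lemma~\ref{lem:eliminate}.
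\end{proof}

\begin{theorem}\label{thm:tester}
Let $\theta\le1/4$ with $1/\theta=(\log n)^{o(1)}$. Consider gain graphs with at most $m$ edges, gains bounded by $\gamma_0=\log^{O(1)}n$, and $W=n^{O(1)}$. There is a $\theta$-tester that whp processes $u$ updates correctly in total time $(m+u)n^{o(1)}$.
\end{theorem}

\begin{proof}
Put $\eta=\theta/(25\log\log n)$, and take an odd $t=O(\theta^{-1}\log(1/\eta))$ with $(1-\theta/12)^{t-1}\le\eta$. We bootstrap Lemma~\ref{lem:phase} for at most
\[
i=\left\lfloor\frac{\log\log n}{2\log t}\right\rfloor
\]
levels. Note that $i\to\infty$ and $t^i\le\sqrt{\log n}$. Level $j$ has margin $\theta-5j\eta\ge\theta/2$, gain bound $\gamma_0^{t^j}$, and $W=n^{O(j+1)}$. All factors hidden by $\Ot(\cdot)$ are thus at most some
\[
\Upsilon=2^{O(\sqrt{\log n}\log\log n)} .
\]

Let $k=2\Upsilon\lceil m^{1/i}\rceil=n^{o(1)}$, $m_0=m$, and $m_{j+1}=\Upsilon\lceil m_j/k\rceil$. Level $j$ has at most $m_j$ edges and works in phases of $\lceil m_j/k\rceil$ updates. If $m_j\le k^2$, it tests $A\preceq N$ directly after each update, in time $\poly(k)$. Otherwise it uses Lemma~\ref{lem:phase}, with a fresh instance of level $j+1$ in each phase. In this case $m_{j+1}\le2\Upsilon m_j/k$, so the recursion ends by level $i$.

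A phase of level $j$ sends at most $m_{j+1}$ updates to level $j+1$, and hence causes at most $k$ phases there. Its cost $P_j$ satisfies $P_j\le m_jn^{o(1)}+kP_{j+1}$. Therefore $P_0\le mn^{o(1)}(2\Upsilon)^{i+1}=mn^{o(1)}$. The top level has at most $1+uk/m$ phases, which gives the time bound. A union bound over the polynomially many phases completes the proof.
\end{proof}

\subsection{From Testing to the Spectral Gap}

\begin{theorem}\label{thm:main}
Let $0<\epsilon<1$ with $1/\epsilon=(\log n)^{o(1)}$. Consider a graph with $n$ nodes, at most $m$ edges, and edge weights and node masses in $[1,n^{O(1)}]$. There is a fully dynamic algorithm that maintains a value in $[(1-\epsilon)\lambda_2,(1+\epsilon)\lambda_2]$ under edge insertions, edge deletions, and mass changes. For any oblivious sequence of $u\le n^{O(1)}$ updates, whp all values are correct and the total time is $(n+m+u)n^{o(1)}$.
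\end{theorem}

\begin{proof}
Let $\theta=\epsilon/c_1$ for a large constant $c_1$. Round the masses to powers of $1+\theta$. This changes $\lambda_2$ by a factor of at most $1+\theta$ and leaves $z=O(\theta^{-1}\log n)$ possible masses. Let $M^*$ be the current total mass. We maintain one gain graph and one $\theta$-tester for each pair $(\lambda,S)$ in a polynomial range, where $\lambda$ is a power of $1+\theta$ and $S$ is a power of $4/3$.

\emph{The static part.} For each possible mass $M\le S$, create $\min(n,\lfloor S/M\rfloor)$ new nodes of that mass, called \emph{slots}. Their total mass is $sS$ for some $s\le z$. With sums ranging over the slots, put
\begin{align*}
\|f\|^2&=\lambda\sum_yM(y)f(y)^2,\qquad V(f)=\|f\|^2-\frac{\lambda}{sS}\Big(\sum_yM(y)f(y)\Big)^2,\\
A_0(f)&=2\|f\|^2-\frac{2\lambda}{S}\Big(\sum_yM(y)f(y)\Big)^2=2(1-s)\|f\|^2+2sV(f).
\end{align*}
The form $V$ is the Laplacian of a complete graph in which the edge $(y,y')$ has leverage score proportional to $M(y)+M(y')$. We can sample by these scores by choosing $y$ uniformly and $y'$ proportionally to mass. By~\cite{SS11}, this gives whp a graph $X$ with $n\log^{O(1)}n$ edges whose Laplacian form $L_X$ is within $1\pm\theta/z$ of $V$.

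Turn each edge of $X$ of weight $c$ into a special edge of conductance $c/4$ and gain $-8s$. As $\deg_X(y)\le2\lambda M(y)$, we can add a special loop of conductance at least $\lambda M(y)/4$ at each slot so that these special edges contribute exactly $\|f\|^2$ to $N$. Choose the gains of the loops so that $A(f)=2(1-s)\|f\|^2+2sL_X(f)$. All gains are $O(z)$, and $|A(f)-A_0(f)|\le2\theta\|f\|^2$.

\emph{The dynamic part.} Add the input graph with ordinary edges. Assign each of its nodes to a distinct slot $y$ of the same mass, and join the two by an ordinary edge of conductance $(z/\theta)^2\lambda M(y)$. Each empty slot gets a special loop of this conductance with gain $0$. Nodes that do not fit wait until a slot is freed. Each update causes $O(1)$ changes, and all nodes fit when $M^*\le S$. Theorem~\ref{thm:tester} gives the running time.

\emph{Correctness.} Consider the value $S$ with $M^*\le S<\frac43M^*$. Given $f$, let $\bar f$ agree with $f$ on the input nodes, copy these values to their slots, and be $0$ on empty slots. Then $\|f-\bar f\|^2\le(\theta/z)^2N(f)$. Since $|A_0(h)|\le2(1+z)\|h\|^2$ for all $h$, we get
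\[
|A(f)-A_0(\bar f)|=O(\theta)N(f),\qquad N(\bar f)\le(1+O(\theta))N(f).
\]

On functions with $f=\bar f$, both $N$ and $A_0$ are diagonal in the eigenbasis of the input Laplacian with respect to the masses. Their ratio $A_0/N$ is $2(1-M^*/S)\in[0,\frac12]$ on the constant function, and $2\lambda/(\lambda+\lambda_j)$ on the eigenvector of $\lambda_j$ for $j\ge2$. Hence $A\succeq-O(\theta)N$. For an absolute constant $c_2$, the gain graph is $\theta$-small if $\lambda_2\ge(1+c_2\theta)\lambda$ and $\theta$-large if $\lambda_2\le(1-c_2\theta)\lambda$.

We output the largest $\lambda$ that is accepted for this $S$, or $0$ if there is none. A non-zero $\lambda_2$ lies in $[n^{-O(1)},n^{O(1)}]$, so the output is within a factor $1\pm O(\theta)$ of $\lambda_2$.
\end{proof}

\section{Applications}

In this section, edge weights are polynomially bounded, and the mass of a node is its weighted degree, or $1$ if it is isolated. An edge update changes two masses, so Theorem~\ref{thm:main} maintains the gap $\lambda_2$ of the normalized Laplacian. Update times are amortized as in that theorem.

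\subsection{Dynamic Expander Certification}

The conductance $\phi$ is the minimum, over all cuts, of the weight of the cut divided by the mass of its lighter side.

\begin{corollary}
There is a fully dynamic algorithm with update time $n^{o(1)}$ that whp maintains an $O(\phi^{-1/2})$-approximation of the conductance. In particular, for any $\phi_0$ it distinguishes $\phi\ge\phi_0$ from $\phi<\phi_0^2/5$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with $\epsilon=1/20$. Cheeger's inequality states that $\phi^2/2\le\lambda_2\le2\phi$ (see~\cite{LP17}). So $\sqrt{\lambda_2}$ lies between $\phi/\sqrt2$ and $\sqrt{2\phi}$. In the two cases to be distinguished, $\lambda_2\ge\phi_0^2/2$ and $\lambda_2<2\phi_0^2/5$, respectively.
\end{proof}

\subsection{Dynamic Mixing Time}

Let $\lambda_n$ be the largest eigenvalue of the normalized Laplacian. The absolute spectral gap is $\min(\lambda_2,2-\lambda_n)$.

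\begin{corollary}
For every constant $\epsilon>0$, there is a fully dynamic algorithm with update time $n^{o(1)}$ that whp maintains a $(1\pm\epsilon)$-approximation of the absolute spectral gap and an $O(\log n)$-approximation of the mixing time of the lazy random walk.
\end{corollary}

\begin{proof}
The normalized Laplacian of the bipartite double cover has the eigenvalues $\lambda_j$ and $2-\lambda_j$. Its gap is therefore the absolute gap of the graph. Each update causes two edge updates in the cover, so we can apply Theorem~\ref{thm:main} to it. The mixing time of the lazy walk is between $\Omega(1/\lambda_2)$ and $O(\log(n)/\lambda_2)$~\cite{LP17}, and we maintain $\lambda_2$ on the graph itself.
\end{proof}

\end{document}
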